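\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\epsilon}{\varepsilon}

\title[Amenable simple groups can be boundedly generated]{On amenable quotients of hyperbolic groups and the bounded generation property of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E32; Secondary 20F06, 20F67, 43A07}
\keywords{bounded generation, amenable group, simple group, virtually special group}

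\begin{document}
\begin{abstract}
We prove that there is an infinite simple group that is amenable and boundedly generated.
We also construct a finitely generated, infinite, amenable, simple group all of whose proper subgroups are locally finite.
Groups of both kinds occur as quotients of every non-elementary virtually special hyperbolic group.
The proof alternates small cancellation quotients with Dehn fillings that create almost invariant measures.
\end{abstract}
\maketitle

\section*{Introduction}

A group is called \emph{boundedly generated} if it is a product $\gen{g_1}\cdots\gen{g_m}$ of finitely many cyclic subgroups.
Polycyclic groups and solvable Baumslag--Solitar groups are easy examples.
Deeper ones are found among arithmetic groups, such as $\SL_m(\Z)$ for $m \geq 3$, see~\cite{CK83}.
Like amenability, bounded generation passes to quotients, so it is an $\mathcal{H}$-property in the terminology of~\cite{BGS}.
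Such properties are naturally tested on just-infinite groups, which by Wilson's classification~\cite{Wilson71} are branch groups or are built from simple or hereditarily just-infinite groups.

For each of the two properties it is known in which of these classes it occurs.
Amenability occurs in all three, as is shown by Grigorchuk's group, by $\Z$, and by the simple groups of Juschenko and Monod~\cite{JM13}.
Amenable simple groups can even be torsion groups of intermediate growth~\cite{Nek18} or, according to the recent preprint~\cite{OpenAI26}, finitely presented.
Bounded generation occurs for $\PSL_3(\Z)$ and for the simple groups of Muranov~\cite{Muranov05}, and Kionke and Schesler~\cite{KS23} completed the picture by proving that it never occurs for branch groups.

This paper is about groups that have both properties.
The solvable examples have only virtually abelian just-infinite quotients, and the known results suggest that nothing else can happen.
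Indeed, branch groups are excluded by~\cite{KS23}.
An infinite, residually finite, boundedly generated group has an infinite linear quotient by a theorem of Pyber and Segal~\cite[Corollary 1.6]{PS07}, so the Tits alternative leaves only virtually cyclic groups in the hereditarily just-infinite case.
There remains the case of simple groups, in which the two properties have been obtained by unrelated methods: small cancellation on the one hand and dynamics on the other.
We show that they are nevertheless compatible.

\begin{theorem}\label{thm:bg}
There is an infinite simple group that is amenable and boundedly generated.
\end{theorem}

A finitely generated infinite simple group is not elementary amenable~\cite{Chou80}.
We know of no earlier boundedly generated amenable group that fails to be elementary amenable.

Small cancellation theory is the source of many groups with extreme properties, such as Ol'shanskii's Tarski monsters~\cite{Ols79,Ols93}.
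It is an old question, recorded by Sapir~\cite[Problem 1.2]{Sapir07}, whether groups of this kind can be amenable.
Our method yields an amenable group whose finitely generated subgroups are as scarce as possible.

\begin{theorem}\label{thm:monster}
There is a finitely generated, infinite, amenable, simple group all of whose proper subgroups are locally finite.
\end{theorem}

Thus every finite subset of this group generates either a finite group or the whole group.
Ershov and Jaikin-Zapirain~\cite{EJ13} obtained the analogous dichotomy, up to finite index, for certain residually finite quotients of Golod--Shafarevich groups.
We do not exclude infinite locally finite subgroups, so Theorem~\ref{thm:monster} does not provide a Tarski monster in the strict sense.

A group is \emph{virtually special} if it has a finite index subgroup that is the fundamental group of a compact special cube complex in the sense of Haglund and Wise~\cite{HW08}.
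Theorems~\ref{thm:bg} and~\ref{thm:monster} follow by applying the next result to a free group.

\begin{theorem}\label{thm:quotients}
Let $\Gamma$ be a non-elementary virtually special hyperbolic group.
\begin{enumerate}
\item $\Gamma$ has an infinite, amenable, simple quotient that is boundedly generated.
\item $\Gamma$ has an infinite, amenable, simple quotient all of whose proper subgroups are locally finite.
\end{enumerate}
\end{theorem}

By Agol's theorem~\cite{Agol13} this applies to every non-elementary hyperbolic group that acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex.
It cannot hold for all hyperbolic groups, since some of them have property $(\mathrm{T})$.

The quotients are direct limits of virtually special hyperbolic groups, and two kinds of steps alternate.
The first makes a quasiconvex subgroup finite, using the height reduction of Agol, Groves, and Manning~\cite{AGM09,Agol13} and Wise's malnormal special quotient theorem~\cite{Wise21}.
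For a suitable subgroup this creates an almost invariant probability measure.
Large finite subgroups play a similar role in the elementary amenable lacunary hyperbolic groups of~\cite{OOS09}.
The second step imposes a relation $w = t^{k_1} a t^{k_2} a \cdots a t^{k_n}$ with $n$ fixed, as in the work of Ol'shanskii~\cite{Ols93} and Muranov~\cite{Muranov05}.
To see that the quotient is still virtually special we use Wise's idea of joining opposite walls across a relator~\cite{Wise04,Wise21}, see also~\cite{FW24}, and a theorem of Groves and Manning~\cite{GM23}.
The main difficulty is that a relator with boundedly many syllables may run along a hyperplane.
We therefore carry one wall that is transverse to $\gen{t}$ through the entire construction.

\section{Walls that are transverse to a cyclic subgroup}

Let $\Gamma$ be a hyperbolic group and let $X$ be its Cayley graph with respect to a finite generating set.
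We refer to~\cite{BH99} for standard facts on hyperbolic groups.
An element $t$ of infinite order lies in a unique maximal virtually cyclic subgroup $E(t)$.
We call $t$ \emph{pure} if $E(t) = \gen{t}$.
A subgroup \emph{avoids} $t$ if it contains no conjugate of a non-trivial power of $t$.
We always include $t$ among the generators and regard the cosets $g\gen{t}$ as bi-infinite paths, called \emph{$t$-lines}.
If a quasiconvex subgroup $J$ avoids $t$, then by the pigeonhole principle the $R$-neighbourhood of a coset $gJ$ meets every $t$-line in a set whose diameter is bounded in terms of $R$.
If $t$ is pure, the same holds for two distinct $t$-lines.

A \emph{cut} is a set of edges of $X$ that every closed path traverses an even number of times.
Equivalently, it is the set of edges between a set of vertices and its complement, the two \emph{sides} of the cut.
Cuts are added modulo $2$, and a locally finite sum of cuts is a cut.
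A \emph{wall} is a pair $(J,c)$, where $J$ is a quasiconvex subgroup and $c$ is a cut that consists of finitely many $J$-orbits of edges.
Expressed in terms of sides, this notion does not depend on the generating set.
The family $(gc)_{g \in \Gamma/J}$ is locally finite.
A cut \emph{crosses} a bi-infinite path if it contains a finite, odd number of its edges.

\begin{definition}
A pair $(\Gamma,t)$ is \emph{admissible} if the following hold:
\begin{enumerate}
\item $\Gamma$ is a virtually special hyperbolic group.
\item $t \in \Gamma$ is pure and $\Gamma \neq \gen{t}$.
\item There is a wall $(J,c)$ such that $J$ avoids $t$ and $c$ crosses some $t$-line.
\end{enumerate}
\end{definition}

In this case $\Gamma$ is non-elementary and has no non-trivial finite normal subgroup.
For example, the free group on $t$ and $a$ gives an admissible pair, with $J = 1$ and $c$ a single edge labelled $t$.
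We use the same letter for $t$ and its images in quotients.

We record two elementary observations.
\begin{itemize}
\item[(C1)] Let $N$ be a normal subgroup and let $c$ be an $N$-invariant cut. If the elements of a generating set of $N$ preserve the sides of $c$, then $c$ descends to a cut in the Cayley graph $X/N$ of $\Gamma/N$.
\item[(C2)] Let $h$ translate a bi-infinite path $p$ along itself and permute a locally finite family of cuts, each of which contains only finitely many edges of $p$. Then the number of edges of their sum in one period of $p$ is congruent modulo $2$ to the number of $\gen{h}$-orbits of members that cross $p$.
\end{itemize}
The following results will be used.
\begin{itemize}
\item[(S1)] A virtually special hyperbolic group is residually finite, and its quasiconvex subgroups are virtually special and separable~\cite{HW08}. Double cosets $HgK$ of quasiconvex subgroups are separable as well~\cite[Theorem 1.1]{Min06}.
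\item[(S2)] Let finitely many walls of a hyperbolic group $\Gamma$ be given, and let $\omega(x,y)$ be the number of their translates that separate $x$ from $y$. If every quasiconvex subgroup with $\omega$-bounded orbits is virtually special, then so is $\Gamma$.
\end{itemize}
To obtain (S2), note that $\Gamma$ acts cocompactly on the dual $\mathrm{CAT}(0)$ cube complex~\cite{Sageev97,HrW14}.
The hyperplane stabilizers are quasiconvex, and hence so are the cell stabilizers~\cite[Theorem A]{GM23}.
The latter have $\omega$-bounded orbits.
Finally, a hyperbolic group that acts cocompactly on a $\mathrm{CAT}(0)$ cube complex with quasiconvex, virtually special cell stabilizers is virtually special~\cite[Theorem D]{GM23}.

\section{Almost invariant measures from Dehn fillings}

Let $\Gamma$ be hyperbolic and let $\cP$ be a finite almost malnormal family of infinite quasiconvex subgroups.
Then $\Gamma$ is hyperbolic relative to $\cP$ by~\cite{Bow12}; see~\cite{Hru10} for relative quasiconvexity.
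A \emph{filling} is a quotient $\bar\Gamma$ of $\Gamma$ by the normal closure of subgroups $N_P \trianglelefteq P$, $P \in \cP$.
A statement holds for \emph{long} fillings if it holds whenever all $N_P$ miss a certain finite subset of $\Gamma \setminus \{1\}$.
It holds for \emph{deep} fillings if there are finite index subgroups $\dot P \leq P$ such that it holds whenever each $N_P$ is a finite index subgroup of $\dot P$.

A relatively quasiconvex subgroup $H$ has finitely many conjugacy classes of infinite subgroups of the form $H \cap gPg^{-1}$.
It is \emph{full} if each of them has finite index in $gPg^{-1}$.
A filling is an \emph{$H$-filling} if each of them contains $gN_Pg^{-1}$.
If $\Gamma$ is residually finite and $H$ is full, then deep fillings are long $H$-fillings.
The \emph{height} of a quasiconvex subgroup $K$ is the largest number of distinct cosets $g_iK$ for which $\bigcap_i g_iKg_i^{-1}$ is infinite.
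It is finite~\cite{GMRS98}, and finite subgroups have height $0$.
We need the following theorems.
\begin{itemize}
\item[(D1)] For long fillings the groups $P/N_P$ embed in $\bar\Gamma$, the group $\bar\Gamma$ is hyperbolic relative to them, and a prescribed finite subset of $\Gamma$ maps injectively~\cite{Osin07}.
\item[(D2)] Let $H$ be full and relatively quasiconvex. For long $H$-fillings the image $\bar H$ is relatively quasiconvex, and the kernel of $H \to \bar H$ is generated by those $gN_Pg^{-1}$ for which $H \cap gPg^{-1}$ is infinite. See~\cite[Section 4]{AGM09} and, for groups with torsion, the appendix of~\cite{Agol13}.
\item[(D3)] Let $K \leq \Gamma$ be infinite and quasiconvex. One can choose $\cP$ so that every member has a finite index subgroup that is conjugate into $K$, the subgroup $K$ is full and relatively quasiconvex, and for long $K$-fillings with all $P/N_P$ finite the image $\bar K$ is quasiconvex of smaller height than $K$. The references are as for (D2).
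\item[(D4)] If $\Gamma$ is virtually special, then deep fillings are hyperbolic and virtually special~\cite[Theorem 12.2]{Wise21}, see also~\cite{AGM16}.
\item[(D5)] Let $H$ be relatively quasiconvex and let $P$ be a maximal parabolic subgroup. There is a constant $C$ with the following property. If $H \cap P \leq P' \leq P$ and all elements of $P' \setminus H$ have length at least $C$, then $\gen{H,P'}$ is relatively quasiconvex, and each of its infinite parabolic subgroups is conjugate within it into $H$ or $P'$~\cite[Theorem 1.1]{MP09}.
\end{itemize}

If $t$ is pure and the members of $\cP$ avoid $t$, then $\cP_t = \cP \cup \{\gen{t}\}$ is again almost malnormal.
We regard a filling of $\cP$ as a filling of $\cP_t$ with $N_{\gen{t}} = 1$.

\begin{lemma}\label{lem:avoid}
In this situation, suppose that $\Gamma$ is virtually special.
Let $H$ be a subgroup that avoids $t$ and is full and relatively quasiconvex with respect to $\cP_t$.
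For deep fillings of $\cP$ the element $t$ is pure in $\bar\Gamma$, and $\bar H$ is quasiconvex and avoids $t$.
\end{lemma}

\begin{proof}
By (D1) the group $\gen{t}$ embeds in $\bar\Gamma$ as a peripheral, hence almost malnormal, subgroup.
Thus $t$ remains pure.
For large $m$, replacing $N_{\gen{t}} = 1$ by $\gen{t^m}$ gives another long $H$-filling.
Since $H$ avoids $t$, it has the same kernel in both fillings by (D2).
So $\bar H$ meets the normal closure of $t^m$ in $\bar\Gamma$ trivially, and therefore avoids $t$.
Now $\bar H$ is relatively quasiconvex without infinite parabolic subgroups.
Hence it is undistorted~\cite{Hru10}, that is, quasiconvex.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $(\Gamma,t)$ be admissible and let $K \leq \Gamma$ be a quasiconvex subgroup that avoids $t$.
Then there is a quotient $\bar\Gamma$ of $\Gamma$ such that $(\bar\Gamma,t)$ is admissible and the image of $K$ is finite.
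\end{proposition}

\begin{proof}
We use induction on the height of $K$ and may assume that $K$ is infinite.
Choose $\cP$ as in (D3).
Its members avoid $t$.
For deep fillings, $\bar\Gamma$ is hyperbolic, virtually special and non-abelian, $t$ is pure, and $\bar K$ is a quasiconvex subgroup of smaller height that avoids $t$.
It therefore suffices to find a suitable wall in $\bar\Gamma$.

We include generators of each $P \in \cP$ in the generating set, so that the cosets $Y = gP$ span connected subgraphs of $X$.
Let $(J,c)$ be a wall such that $J$ avoids $t$ and $c$ crosses the $t$-line $T = \gen{t}$.
The elements $g$ for which $gc$ crosses $T$ form finitely many double cosets $\gen{t}gJ$.
By (S1) there is a finite index normal subgroup $M$ that misses all of them except $\gen{t}J$.
Put $\Gamma_1 = MJ$ and $\gen{t^m} = \Gamma_1 \cap \gen{t}$.
The members of $(gc)_{g \in \Gamma_1/J}$ that cross $T$ form a single $\gen{t^m}$-orbit.
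By (C2) the cut
\[
c_1 = \sum_{g \in \Gamma_1/J} gc
\]
contains an odd number of edges of $T$ between $1$ and $t^m$.

Next we enlarge $J$ to a full subgroup, following~\cite{MMP10}.
Let $Y_1,\dots,Y_s$ represent the $J$-orbits of those cosets $Y$ of members of $\cP$ that contain an edge of $c$ or for which $J \cap \Stab(Y)$ is infinite.
Starting with $H = J$, apply (D5) for the family $\cP_t$ successively to $\Stab(Y_1),\dots,\Stab(Y_s)$.
At each step $H \cap \Stab(Y_i)$ is finite, has finite index in $\Stab(Y_i)$, or is conjugate to the intersection of $J$ with a maximal parabolic subgroup.
Hence it is quasiconvex and separable, and $P'$ can be chosen of finite index in $\Stab(Y_i) \cap \Gamma_1$.
We obtain a full relatively quasiconvex subgroup $J \leq J^+ \leq \Gamma_1$ that avoids $t$ and meets each $\Stab(Y_i)$ in a subgroup of finite index.
Let $c^+ = \sum_{g \in J^+/J} gc$, and let $J_0^+ \leq J^+$ be the subgroup of index at most $2$ that preserves the sides of $c^+$.

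Take the filling so deep that it is a $J_0^+$-filling, that its kernel $N$ lies in $M$, and that Lemma~\ref{lem:avoid} applies to $J^+$.
Consider the $N$-invariant cut
\[
\bar c = \sum_{g \in NJ^+/J^+} gc^+.
\]
Let $Y = yP$ and $h \in yN_Py^{-1}$.
If $gc^+$ contains no edge of $Y$, it does not separate $y$ from $hy$.
If it contains such an edge, then $g^{-1}Y$ is a $J^+$-translate of some $Y_i$.
Thus $g^{-1}hg \in J_0^+$, and again $gc^+$ does not separate $y$ from $hy$.
By (C1) the cut $\bar c$ descends to $X/N$.
Hence $(\bar J^+,\bar c)$ is a wall of $\bar\Gamma$, and $\bar J^+$ avoids $t$.
Finally, $c_1$ is the sum of the cuts $g\bar c$ with $g \in \Gamma_1/NJ^+$.
By (C2) one of them crosses $T$.
\end{proof}

The next lemma supplies the subgroups to which Proposition~\ref{prop:finite} will be applied.

\begin{lemma}\label{lem:boxes}
Let $\Gamma$ be a virtually special hyperbolic group and let $t \in \Gamma$ have infinite order.
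There is a normal subgroup $L$ such that $\Gamma/L$ is virtually abelian, $L$ avoids $t$, and every finite subset of $L$ lies in a subgroup of $L$ that is quasiconvex in $\Gamma$.
\end{lemma}

\begin{proof}
Let $M_0 \leq \Gamma$ be a finite index subgroup that acts freely on a $\mathrm{CAT}(0)$ cube complex $Y$ with compact special quotient.
No element of $M_0$ swaps the sides of a hyperplane, and hyperplanes that cross each other lie in different orbits.
A non-trivial power $u \in M_0$ of $t$ has a combinatorial geodesic axis~\cite{Hag23}.
Fix a halfspace $\mathfrak{h}$ that the axis enters.
The elements $g \in M_0$ such that the axis leaves $g\mathfrak{h}$ form finitely many double cosets $\gen{u}g\Stab(\mathfrak{h})$, none of which contains $1$.
By (S1) they are missed by some finite index subgroup $M \leq M_0$ that is normal in $\Gamma$.

Coorient the hyperplanes $M$-invariantly, let $d$ be the number of their $M$-orbits, and fix a vertex $y_0$.
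For a vertex $y$, let the $i$-th coordinate of $f(y) \in \Z^d$ be the signed number of hyperplanes in the $i$-th orbit that a path from $y_0$ to $y$ crosses.
There is a homomorphism $\chi \colon M \to \Z^d$ with $f(gy) = \chi(g) + f(y)$.
The axis never leaves an $M$-translate of $\mathfrak{h}$, so no non-trivial power of $u$ lies in $L_0 = \ker\chi$.

For $R \in \N$ consider the subcomplex spanned by $f^{-1}([-R,R]^d)$, and let $Y_R$ be the component that contains $y_0$.
The edges at a corner of a cube change distinct coordinates of $f$.
Thus a cube lies in $Y_R$ as soon as the edges at one of its corners do.
So $Y_R$ is locally convex, and hence convex.
Two vertices in the same $M$-orbit with the same value of $f$ lie in the same $L_0$-orbit.
It follows that the stabilizer $K_R$ of $Y_R$ in $L_0$ acts cocompactly on $Y_R$ and is therefore quasiconvex.
Moreover, $L_0$ is the ascending union of the $K_R$.

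Let $L$ be the intersection of the finitely many $\Gamma$-conjugates $g_iL_0g_i^{-1}$ of $L_0$.
It is the ascending union of the quasiconvex subgroups $\bigcap_i g_iK_Rg_i^{-1}$ and has the required properties.
\end{proof}

\begin{proposition}\label{prop:measure}
Let $(\Gamma,t)$ be admissible, let $S \subseteq \Gamma$ be finite, and let $\epsilon > 0$.
There are a quotient $\bar\Gamma$ such that $(\bar\Gamma,t)$ is admissible and a probability measure $\mu$ on $\bar\Gamma$ with $\|\mu s - \mu\|_1 \leq 2\epsilon$ for all $s \in S$.
\end{proposition}

\begin{proof}
Let $L$ be as in Lemma~\ref{lem:boxes}.
Choose a non-empty finite set $\Phi \subseteq \Gamma/L$ with $|\Phi s \setminus \Phi| \leq \epsilon|\Phi|$ for all $s \in S$, and a lift $g_\phi \in \Gamma$ of each $\phi \in \Phi$.
The elements $g_\phi s g_{\phi s}^{-1}$ with $s \in S$ and $\phi, \phi s \in \Phi$ lie in a quasiconvex subgroup $K \leq L$.
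By Proposition~\ref{prop:finite} there is an admissible quotient in which the image $\bar K$ is finite.
Let $\mu$ be the average over $\phi \in \Phi$ of the uniform measures on the cosets $\bar K g_\phi$.
The estimate holds because $\bar K g_\phi s = \bar K g_{\phi s}$ whenever $\phi, \phi s \in \Phi$.
\end{proof}

\section{Relations with a bounded number of syllables}\label{sec:relations}

Put $n = 10^6$.
Let $t$ be a pure element of a hyperbolic group $\Gamma$, let $a_1,\dots,a_n \in \Gamma \setminus \gen{t}$, and for $k \in \N$ consider the word
\begin{equation}\label{eq:relator}
r = t^{(n+1)k}a_1\, t^{(n+2)k}a_2 \cdots t^{2nk}a_n.
\end{equation}
Let $N$ be the normal closure of $r$ and let $\bar\Gamma = \Gamma/N$.
It is essential for bounded generation that $n$ does not depend on $\Gamma$.

\begin{proposition}\label{prop:relation}
Suppose that $(\Gamma,t)$ is admissible.
For all sufficiently large $k$ the pair $(\bar\Gamma,t)$ is admissible, and a prescribed finite subset of $\Gamma$ maps injectively to $\bar\Gamma$.
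\end{proposition}

Throughout this section $k$ is large, and $O(1)$ denotes a quantity that is bounded independently of $k$.
We include the $a_i$ among the generators, and write $d$ for the metric of $X$ and $\bar d(x,y) = d(x,Ny)$.

\subsection{The geometry of the quotient}
Let $\Lambda$ be the bi-infinite path through $1$ labelled $\cdots rrr \cdots$.
Its translates are called \emph{relator lines}.
The edges of a relator line labelled $a_i$ are its \emph{corners}, and the segments between consecutive corners are its \emph{syllables}.
Since $a_i \notin E(t)$, the paths labelled $t^pa_it^q$ are uniform quasi-geodesics.
By the local-to-global principle, relator lines are quasi-geodesics with constants independent of $k$.

\begin{lemma}\label{lem:pieces}
For every $R$ the following holds if $k$ is large.
If a subpath of $\Lambda$ of length $10nk$ lies in the $R$-neighbourhood of $g\Lambda$, then $g \in \gen{r}$.
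In particular, $r$ is pure.
\end{lemma}

\begin{proof}
The subpath $p$ is at Hausdorff distance $O(1)$ from a subpath $p'$ of $g\Lambda$, and it contains three consecutive corners at least $nk$ steps away from its ends.
A corner joins two distinct $t$-lines, and distinct $t$-lines stay close only for time $O(1)$.
Hence, away from the ends, each corner of one path is $O(1)$-close to a corner of the other.
So two consecutive syllables of $p$ correspond to two consecutive syllables of $p'$ that lie on the same $t$-lines and have the same lengths up to $O(1)$.
The exponents in~\eqref{eq:relator} differ by at least $k$.
Thus corresponding syllables have the same position in $r$, and the two lines run in the same direction.
If the middle corner of $p$ leads from $h$ to $ha_i$, then that of $p'$ leads from $ht^\alpha$ to $ht^\alpha a_i = ha_it^\beta$ for some $\alpha,\beta \in \Z$.
As $a_i \notin E(t)$, we get $\alpha = 0$.
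So $h$ and $g^{-1}h$ occupy the same position in a period of $\Lambda$, that is, $g \in \gen{r}$.
\end{proof}

Let $\tau$ be the stable length of $t$, and put $\ell = \tau|r|$ and $\theta = \ell/1000$, where $|r| \geq n^2k$ is the length of the word $r$.
Points that are $j \leq 2|r|$ steps apart on a relator line have distance $\tau j + O(1)$.

A \emph{line} is a relator line or a $t$-line.
For a line $A$ let $\pi_A(x)$ be the set of points of $A$ closest to $x$.
For points or sets $P,Q$ put $d_A(P,Q) = \diam(\pi_A(P) \cup \pi_A(Q))$.
This function satisfies the triangle inequality; the formalism is borrowed from~\cite{BBF15}.
A configuration of boundedly many points, geodesics and lines can be approximated by a tree with error $O(1)$, and we use this freely.
In particular, $\diam\pi_A([x,y]) \leq d_A(x,y) + O(1)$.
If $d_A(x,y) \geq \theta$, then $[x,y]$ is $O(1)$-close to the path that leads from $x$ to $\pi_A(x)$, along $A$ to $\pi_A(y)$, and on to $y$.

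\begin{lemma}\label{lem:projections}
The following statements hold.
\begin{enumerate}
\item[(P1)] If $A$ and $B$ are distinct lines, then $\diam\pi_A(B) \leq \theta$.
\item[(P2)] If $A$ and $B$ are distinct lines and $d_A(x,B) > 2\theta$, then $d_B(x,A) \leq 2\theta$.
\item[(P3)] For every vertex $x$ and $1 \neq g \in N$ there is a relator line $A$ with $d_A(x,gx) \geq \ell - \theta$.
\item[(P4)] If $p,q$ lie on a relator line, then $\bar d(p,q) \leq |d(p,q) - \ell| + O(1)$. If $d(x,y) = \bar d(x,y)$, then $d_A(x,y) \leq \ell/2 + \theta$ for every relator line $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For two relator lines, (P1) follows from Lemma~\ref{lem:pieces}.
A $t$-line follows a relator line for at most one syllable, up to $O(1)$, and this gives the mixed cases.
In (P2) the projection of $x$ to $A$ is far from $\pi_A(B)$, so $\pi_B(x)$ is $O(1)$-close to $\pi_B(A)$.
For the first part of (P4) translate $p$ by one period towards $q$.
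The second part follows by applying the first to projections of $x$ and $y$.

For (P3) we use Ol'shanskii's version of Greendlinger's lemma~\cite{Ols93} in the form of~\cite[Lemma 4.4]{Osin10}.
Given quasi-geodesic constants and $0 < \mu \leq 1/16$, it provides $\epsilon$ and $\rho$ with the following property.
Let $\mathcal{R}$ be a set of quasi-geodesic words of length at least $\rho$ that is closed under inversion and cyclic shifts.
Assume that $YRY^{-1} = R'$ holds in $\Gamma$ whenever $R,R' \in \mathcal{R}$ have prefixes $U,U'$ with $\max(|U|,|U'|) \geq \mu|R|$ and $U' = YUZ$ in $\Gamma$, where $|Y|,|Z| \leq \epsilon$.
Then every geodesic word that represents a non-trivial element of the normal closure of $\mathcal{R}$ has a subword that equals $YUZ$ in $\Gamma$, where $|Y|,|Z| \leq \epsilon$ and $U$ is a prefix of some $R \in \mathcal{R}$ with $|U| > (1-13\mu)|R|$.

Let $\mathcal{R}$ consist of the cyclic shifts of $r^{\pm 1}$ and let $\mu = 10/n$.
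By Lemma~\ref{lem:pieces}, the paths labelled $U$ and $U'$ in the assumption lie on the same relator line.
They run in the same direction, and both $YRY^{-1}$ and $R'$ translate by one period in this direction.
So the assumption holds, and we obtain $A$ with $d_A(x,gx) \geq (1-13\mu)\ell - O(1)$.
\end{proof}

By (P3), $N$ contains no non-trivial element of length at most $\ell/2$.
By (P1) and (P3), $t$ has infinite order in $\bar\Gamma$.
Let us call $Q \subseteq X$ \emph{good} if $\diam\pi_A(Q) \leq 0.6\,\ell$ for all relator lines $A$.
Lifts of geodesics of $X/N$ are good by (P4).

\begin{lemma}\label{lem:hyperbolic}
The group $\bar\Gamma$ is hyperbolic, and $d(x,y) \leq 3\bar d(x,y)$ for every good geodesic $[x,y]$.
\end{lemma}

\begin{proof}
Suppose that a non-trivial closed path in $X/N$ is a $10\ell$-local geodesic.
Its lift, from $x$ to $gx$ say, is a $10\ell$-local geodesic in $X$.
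Hence it is a $(2,O(1))$-quasi-geodesic that is $O(1)$-close to $[x,gx]$, and $g \neq 1$.
By (P3) it has a subpath of length at most $2\ell$ whose ends are $O(1)$-close to two points at distance $0.9\,\ell$ on a relator line.
This contradicts (P4).
So $\bar\Gamma$ has a Dehn presentation and is hyperbolic.

We prove the inequality by induction on $\bar d(x,y)$.
Let $y' \in Ny$ be closest to $x$.
We may assume that $y' \neq y$ and choose a relator line $A$ with $d_A(y,y') \geq \ell - \theta$.
From $d_A(x,y) \leq 0.6\,\ell$ and $d_A(x,y') \leq 0.501\,\ell$ we obtain
\[
d_A(x,y') \geq 0.399\,\ell, \qquad d_A(x,y) \geq 0.498\,\ell, \qquad |d_A(y,y') - \ell| \leq 0.101\,\ell.
\]
Let $x_1 \in [x,y]$ be a vertex that is $O(1)$-close to $\pi_A(y)$, and put $s = d(x,A)$.
Then $d(x,x_1) \leq s + 0.61\,\ell$, and (P4) gives
\[
\bar d(x_1,y) \leq 0.101\,\ell + d(A,y') + O(1) \leq \bar d(x,y) - s - 0.29\,\ell.
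\]
The induction hypothesis for $[x_1,y]$ now yields the claim.
\end{proof}

\begin{lemma}\label{lem:parallel}
Let $Q \subseteq X$ be a non-empty set of vertices with $\diam\pi_A(Q) \leq 0.55\,\ell$ for all relator lines $A$.
Suppose that $uNQ = NQ$ for some element $u \neq 1$ that stabilizes a $t$-line $T$.
Then $\pi_T(gQ)$ is unbounded for some $g \in N$.
\end{lemma}

\begin{proof}
The union $\hat Q$ of all geodesics between points of $Q$ is good and $O(1)$-quasiconvex.
Fix $y \in T$ and replace $Q$ by an $N$-translate for which $d(y,\hat Q)$ is minimal.
We claim that $d_A(y,z) \leq 0.9\,\ell$ for all $z \in Q$ and all relator lines $A$.
Otherwise, up to $O(1)$, the set $\pi_A(\hat Q)$ is a segment on one side of $\pi_A(y)$ whose near end is at distance at least $0.3\,\ell$ and whose far end is at distance at least $0.9\,\ell$.
Translating $y$ by one period of $A$ towards this segment decreases its distance from $\hat Q$ by at least $0.2\,\ell - O(1)$, contrary to minimality.

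Suppose that $\pi_T(Q)$ is bounded.
Fix $z \in Q$.
For large $j$ put $y' = u^jy$ and choose $z' \in Nz \cap u^jQ$.
The projections of $[y,z]$ and $[y',z']$ to $T$ are then more than $\ell$ apart.
In particular $z \neq z'$, so there is a relator line $A$ with $d_A(z,z') \geq \ell - \theta$.
We have $d_A(y,y') \leq \theta$, and both $d_A(y,z)$ and $d_A(y',z')$ are at most $0.9\,\ell$ by the claim.
Hence both exceed $\theta$, and $A$ passes $O(1)$-close to $[y,z]$ and to $[y',z']$.
This contradicts $\diam\pi_T(A) \leq \theta$.
\end{proof}

\subsection{Walls in the quotient}
From now on $(\Gamma,t)$ is admissible, with wall $(J,c)$.
Let $\cW$ be the family that consists of two copies of $(gc)_{g \in \Gamma/J}$.
When we project a member of $\cW$, or say that it meets a set, we refer to the endpoints of its edges.
The members of $\cW$ are uniformly quasiconvex.
Since $J$ avoids $t$, their projections to lines have diameter $O(1)$.

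Let $\nu > 0$ be the number of $\gen{t}$-orbits of members of $\cW$ that cross the $t$-line $\gen{t}$.
A member that meets a syllable far from the corners crosses $\Lambda$ if and only if it crosses the $t$-line of that syllable.
Hence $\nu j + O(1)$ of the members that cross $\Lambda$ have their first edge on $\Lambda$ in a given subpath of length $j \leq |r|$.
We list the members that cross $\Lambda$ as $(W_i)_{i \in \Z}$, ordered by these first edges, so that $rW_i = W_{i+2q}$ for some $q$.
The shift is even because we took two copies.
For $g \in \Gamma$ we call $gW_{i+q}$ the \emph{successor} of $gW_i$ along $g\Lambda$, and we call the two \emph{opposite} along $g\Lambda$.
This is well defined by Lemma~\ref{lem:pieces}.
If $H$ and $H'$ are opposite along $A$, then $d_A(H,H') = \ell/2 + O(1)$.

A \emph{chain} is a sequence $H_0,A_1,H_1,\dots,A_m,H_m$ with $m \geq 0$, in which $H_{i-1}$ and $H_i$ are opposite along the relator line $A_i$ and $A_i \neq A_{i+1}$.

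\begin{lemma}\label{lem:chain}
Given a chain and vertices $x \in H_0$ and $y \in H_m$, we have
\[
d_{A_i}(x,H_{i-1}) \leq 3\theta, \qquad d_{A_i}(H_i,y) \leq 3\theta, \qquad |d_{A_i}(x,y) - \ell/2| \leq 7\theta
\]
for all $i$.
Moreover, $d_B(x,y) \leq 5\theta$ for every line $B \notin \{A_1,\dots,A_m\}$.
\end{lemma}

\begin{proof}
The second inequality is clear for $i = m$.
Suppose that it holds for $i+1$.
As $A_i$ meets $H_i$, we have $d_{A_{i+1}}(A_i,H_i) \leq 2\theta$, and so $d_{A_{i+1}}(A_i,y) \geq \ell/2 - 6\theta$.
Now (P2) gives $d_{A_i}(A_{i+1},y) \leq 2\theta$.
Since $A_{i+1}$ meets $H_i$, the second inequality follows for $i$.
The first is symmetric, and the third is a consequence of the first two.

Let $B$ be another line.
By the third inequality and (P2), for every $i$ we have $d_B(x,A_i) \leq 2\theta$ or $d_B(A_i,y) \leq 2\theta$.
Put $A_0 = \{x\}$ and $A_{m+1} = \{y\}$.
Then some $i \in \{0,\dots,m\}$ satisfies $d_B(x,A_i) \leq 2\theta$ and $d_B(A_{i+1},y) \leq 2\theta$.
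Both $A_i$ and $A_{i+1}$ meet $H_i$, so $d_B(x,y) \leq 5\theta$.
\end{proof}

Let $[H]$ be the class of $H \in \cW$ under the equivalence relation generated by opposition and by the action of $N$.
The group $\bar\Gamma$ permutes these classes with at most two orbits.
Let $J_H \leq \bar\Gamma$ be the stabilizer of $[H]$, and let $c_H$ be the sum of the members of $[H]$.

\begin{lemma}\label{lem:wall}
The cut $c_H$ descends to $X/N$, the pair $(J_H,c_H)$ is a wall of $\bar\Gamma$, and $J_H$ avoids $t$.
\end{lemma}

\begin{proof}
Modulo the period of a relator line, the members of $[H]$ that cross it come in opposite pairs.
By (C2) the conjugates of $r$ preserve the sides of $c_H$, so $c_H$ descends by (C1).

Let $\mathcal{C}$ be the set of ends $H_m$ of those chains with $H_0 = H$ in which every $H_i$ is the successor of $H_{i-1}$ along $A_i$.
Then $[H] = N\mathcal{C}$.
Indeed, a member opposite to $H_m$ along $A$ is an $N$-translate of $H_{m-1}$ if $A = A_m$, and of the successor of $H_m$ along $A$ otherwise.
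Two such chains can only branch along distinct lines, so any two members of $\mathcal{C}$ are joined by a chain within $\mathcal{C}$.
Let $Q$ be the union of the members of $\mathcal{C}$.
By Lemma~\ref{lem:chain} its projections to relator lines have diameter at most $0.55\,\ell$, and its projections to $t$-lines are bounded.
Lemma~\ref{lem:parallel} shows that $J_H$ avoids $t$.

Let $x,y \in Q$ be joined by a chain as in Lemma~\ref{lem:chain}.
The geodesic $[x,y]$ is good, and for each $i$ it contains a point within $\ell$ of both $H_{i-1}$ and $H_i$.
As the $H_i$ are uniformly quasiconvex, $[x,y]$ lies in the $2\ell$-neighbourhood of $Q$.
Its image in $X/N$ is a uniform quasi-geodesic by Lemma~\ref{lem:hyperbolic}.
Hence the image of $Q$ is quasiconvex.
An element that maps one member of $[H]$ to another stabilizes $[H]$.
Thus $J_H$ has finitely many orbits on the image of $Q$.
It follows that $J_H$ is quasiconvex and has finitely many orbits on $c_H$.
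\end{proof}

\begin{lemma}\label{lem:once}
Let $H \in \cW$ meet a good set $\gamma$.
Suppose that $d_A(H,z) \leq 0.4\,\ell$ for all $z \in \gamma$ and all relator lines $A$ that $H$ crosses.
Then no other member of $[H]$ meets $\gamma$.
\end{lemma}

\begin{proof}
Let $x \in H \cap \gamma$, and let $z \in H' \cap \gamma$ with $H' \in [H]$.
There is a chain from $H_0 = H$ to $H_m = gH'$ for some $g \in N$.
If $g = 1$, then $m = 0$ and $H' = H$, since otherwise $d_{A_1}(x,z) \geq \ell/2 - 7\theta$.

Suppose that $g \neq 1$, and choose a relator line $A$ with $d_A(z,gz) \geq \ell - \theta$.
As $\gamma$ is good, $d_A(x,gz) > 5\theta$.
By Lemma~\ref{lem:chain} we have $A = A_i$ for some $i$, and $d_{A_i}(x,z) \geq \ell/2 - 8\theta$.
The hypothesis implies $A_i \neq A_1$.
Lemma~\ref{lem:chain}, applied to $x$ and to a vertex of $H_0 \cap A_1$, gives $d_{A_i}(A_1,z) \geq \ell/2 - 14\theta$.
So $d_{A_1}(A_i,z) \leq 2\theta$ by (P2).
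For a vertex $y \in A_i \cap H_i$ the same lemma gives $d_{A_1}(x,y) \geq \ell/2 - 7\theta$.
Thus $d_{A_1}(x,z) \geq \ell/2 - 9\theta$, contrary to the hypothesis.
\end{proof}

Let $\omega(x,y)$ be the number of classes $[H]$ such that $c_H$ separates $x$ from $y$.
It depends only on the images of $x$ and $y$ in $X/N$.

\begin{lemma}\label{lem:count}
If $[x,y]$ is a good geodesic, then there are at most $\omega(x,y)$ relator lines $B$ with $d_B(x,y) \geq 20\theta$.
\end{lemma}

\begin{proof}
Given such a line $B$, choose $H \in \cW$ that crosses $B$ within $O(1)$ of the midpoint between $\pi_B(x)$ and $\pi_B(y)$.
Since $\diam\pi_B(H) = O(1)$, the shortest paths from $x$ and from $y$ to $B$ miss $H$.
Hence $H$ separates $x$ from $y$.
For $z \in [x,y]$ we have $d_B(H,z) \leq 0.3\,\ell + O(1)$.
If $H$ crosses a relator line $A \neq B$, then $d_B(A,H) \leq 2\theta$, so that $d_B(x,A)$ and $d_B(y,A)$ exceed $2\theta$.
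By (P2) we get $d_A(x,y) \leq 4\theta$, and hence $d_A(H,z) \leq 6\theta$ for all $z \in [x,y]$.
Thus Lemma~\ref{lem:once} applies, and $c_H$ separates $x$ from $y$.
The bound $d_A(x,y) \leq 4\theta$ also shows that distinct lines $B$ yield distinct members $H$.
These lie in distinct classes by Lemma~\ref{lem:once}.
\end{proof}

\begin{lemma}\label{lem:lift}
Every infinite quasiconvex subgroup $V \leq \bar\Gamma$ with $\omega$-bounded orbits is isomorphic to a quasiconvex subgroup of $\Gamma$.
\end{lemma}

\begin{proof}
The group $V$ contains an element of infinite order, and a power of it translates a bi-infinite geodesic of $X/N$; see the proof of~\cite[Theorem III.$\Gamma$.3.17]{BH99}.
Lift this geodesic to a good geodesic $\gamma$ in $X$ and the power to an element $g$ that translates $\gamma$.
Then $\diam\pi_A(\gamma) \leq 20\theta$ for every relator line $A$.
Otherwise the $\gen{g}$-translates of $A$, which are distinct because $\gamma$ is good, would make $\omega$ unbounded on a $\gen{g}$-orbit by Lemma~\ref{lem:count}.

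Fix a vertex $x \in \gamma$.
For $v \in V$ choose a lift $\tilde v \in \Gamma$ with $d(x,\tilde vx) = \bar d(x,\tilde vx)$.
We claim that
\begin{equation}\label{eq:small}
d_B(x,\tilde vx) \leq \ell/4 \quad\text{for every relator line } B.
\end{equation}
Suppose that this fails for $B$.
Then $\gamma$ and $\tilde v\gamma$ have distant projections to $B$, and so have no common point at infinity.
Put $h = g^M\tilde vg^M$ with $M$ large.
Up to $O(1)$, the geodesic $[x,hx]$ follows $\gamma$ during its first $2\ell$ steps and $h\gamma$ during its last $2\ell$ steps, both in the positive direction.
Hence the Gromov products $(h^{i-1}x \mid h^{i+1}x)_{h^ix}$ are $O(1)$, and for every $j$ the concatenation of the segments $h^i[x,hx]$, $0 \leq i < j$, is $O(1)$-close to $[x,h^jx]$.
Each subsegment of $[x,h^jx]$ of length at most $\ell$ is therefore $O(1)$-close to a subsegment of a translate of $[x,hx]$ or of $\gamma$.
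Since $d_A(x,hx) \leq \ell/2 + 41\theta$ for all relator lines $A$, it follows that $[x,h^jx]$ is good.
Its projections to the $j$ lines $h^ig^MB$ have diameter at least $\ell/4 - 41\theta$.
These lines are distinct, because the good geodesic follows them at places that are far apart.
Lemma~\ref{lem:count} gives $\omega(x,h^jx) \geq j$.
This is impossible since $h$ maps into $V$, and~\eqref{eq:small} is proved.

For $v,w \in V$ the vertices $\tilde v\tilde wx$ and $\widetilde{vw}x$ lie in the same $N$-orbit.
By~\eqref{eq:small} their projections to any relator line are at most $3\ell/4$ apart, so they coincide by (P3).
Thus $v \mapsto \tilde v$ is a homomorphism.
It preserves the displacement of $x$ and is therefore a quasi-isometric embedding.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relation}]
We noted after Lemma~\ref{lem:projections} that short elements survive in $\bar\Gamma$ and that $t$ has infinite order.
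In particular, $\bar\Gamma$ is non-abelian.
It is hyperbolic by Lemma~\ref{lem:hyperbolic}, and virtually special by Lemmas~\ref{lem:wall} and~\ref{lem:lift} together with (S1) and (S2).

Let $T = \gen{t}$, and let $f \in \Gamma$ map into the maximal virtually cyclic subgroup of $\bar\Gamma$ containing $t$.
Then $NfT$ is invariant under a non-trivial power of $t$.
By Lemma~\ref{lem:parallel} some $t$-line $gfT$ with $g \in N$ has unbounded projection to $T$.
Hence $gf \in \gen{t}$, and $t$ is pure in $\bar\Gamma$.

Finally, let $H \in \cW$ cross $T$.
By (P1), Lemma~\ref{lem:once} applies to $\gamma = T$, so $c_H$ crosses $T$.
By Lemma~\ref{lem:wall} the wall $(J_H,c_H)$ is as required.
\end{proof}

\section{Amenable simple groups can be boundedly generated}

We first show that admissible pairs are abundant.
Call a subgroup of a hyperbolic group \emph{small} if one of its finite index subgroups lies in a quasiconvex subgroup of infinite index.

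\begin{lemma}\label{lem:exist}
Let $\Gamma$ be a non-elementary virtually special hyperbolic group without non-trivial finite normal subgroups.
Let $K$ be a quasiconvex subgroup of infinite index and let $L$ be a subgroup that is not small.
Then there is an element $t \in L$ such that $(\Gamma,t)$ is admissible and $K$ avoids $t$.
\end{lemma}

\begin{proof}
Let $M_0$ and $Y$ be as in the proof of Lemma~\ref{lem:boxes}.
Let $\mathcal{K}$ consist of $K$ and of representatives for the finitely many conjugacy classes of hyperplane stabilizers of infinite index in $M_0$.
No finite index subgroup of $L$ is conjugate into a member of $\mathcal{K}$.
By~\cite[Proposition 1]{Min05} this implies that all members of $\mathcal{K}$ avoid some element $x \in L$ of infinite order.

Virtually cyclic subgroups and centralizers of non-trivial finite subgroups of $\Gamma$ are quasiconvex of infinite index.
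So $L$ is non-elementary and normalizes no non-trivial finite subgroup.
Such a subgroup contains a pure element $u$, see~\cite[Lemma 5.6]{Hull16}.
If $x \in \gen{u}$, put $t = u$.
Otherwise let $t$ be the word~\eqref{eq:relator} formed with powers of $u$ and with $a_1 = \dots = a_n = x^p$, where $p$ is large and $k$ is large in terms of $p$.
This element is pure by Lemma~\ref{lem:pieces}.
Spelled in the letters $u$ and $x$, its periodic path is a quasi-geodesic with constants independent of $p$ and $k$.
If a power of $t$ were conjugate into a member of $\mathcal{K}$, this path, and with it a segment labelled $x^p$, would lie uniformly close to a coset of that member.
This is impossible for large $p$.
In both cases $t \in L$ is pure and is avoided by all members of $\mathcal{K}$.

The combinatorial axis of a power of $t$ in $M_0$ crosses some hyperplane.
This hyperplane has an infinite orbit, so its stabilizer $J$ avoids $t$.
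Pulling back its halfspaces along an $M_0$-equivariant quasi-isometry from $\Gamma$ to the vertex set of $Y$, we obtain a wall $(J,c)$ that crosses the $t$-line $\gen{t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotients}]
Let $\Gamma_0$ be the quotient of $\Gamma$ by its maximal finite normal subgroup.
It is again virtually special, since a torsion-free finite index subgroup of $\Gamma$ embeds in it.
Fix a finite ordered generating set $S$ of $\Gamma_0$.
For both assertions we construct epimorphisms
\[
\Gamma_0 \longrightarrow \Gamma_1 \longrightarrow \Gamma_2 \longrightarrow \cdots
\]
of groups that belong to admissible pairs; for $\Gamma_0$ such a pair exists by Lemma~\ref{lem:exist}.
For odd $j$ we obtain $\Gamma_j$ from $\Gamma_{j-1}$ by applying Proposition~\ref{prop:measure} to $S$ and $\epsilon = 1/j$.
Let $G$ be the direct limit.
The resulting measures push forward to almost invariant probability measures on $G$, so $G$ is amenable by Reiter's criterion.
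Moreover, $G$ is not virtually cyclic, for otherwise it would be finitely presented and hence equal to some $\Gamma_j$.
It remains to describe the steps with even $j$.

For the first assertion we keep the same element $t$ throughout.
Choose elements $w_2,w_4,\dots$ of $\Gamma_0$ among which every element occurs infinitely often.
If $w_j \in \gen{t}$ holds in $\Gamma_{j-1}$, put $\Gamma_j = \Gamma_{j-1}$.
Otherwise let $a$ be the first element of $S$ that does not lie in $\gen{t}$ in $\Gamma_{j-1}$.
Apply Proposition~\ref{prop:relation} with $a_1 = \dots = a_{n-1} = a$, with $a_n = w_j^{-1}$, and with $k$ divisible by $j!$.
The generator $a$ is eventually independent of $j$.
For this generator, every $w \in G \setminus \gen{t}$ can be written as
\begin{equation}\label{eq:bg}
w = t^{k_1} a t^{k_2} a \cdots a t^{k_n},
\end{equation}
with all exponents divisible by any prescribed positive integer.
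In particular $G = (\gen{t}\gen{a})^n$ is boundedly generated.
Let $\pi$ be an epimorphism from $G$ to a finite group.
Since $\gen{t}$ has infinite index, every fibre of $\pi$ contains an element $w \notin \gen{t}$, and~\eqref{eq:bg} gives $\pi(w) = \pi(a)^{n-1}$.
So $G$ has no non-trivial finite quotient.
Its quotient by a maximal proper normal subgroup is infinite, simple, amenable and boundedly generated.

For the second assertion we allow $t$ to change.
Let $L_2,L_4,\dots$ be the finitely generated subgroups of $\Gamma_0$, and let $L$ be the image of $L_j$ in $\Gamma_{j-1}$.
Suppose first that $L$ is small, so that a finite index subgroup of $L$ lies in a quasiconvex subgroup $K$ of infinite index.
By Lemma~\ref{lem:exist}, applied to $K$ and the whole group, there is an admissible pair $(\Gamma_{j-1},t)$ such that $K$ avoids $t$.
Proposition~\ref{prop:finite} then provides $\Gamma_j$ in which $L$ has finite image.

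If $L$ is not small, choose an admissible pair $(\Gamma_{j-1},t)$ with $t \in L$, and an element $a \in L$ that does not commute with $t$.
For each $s \in S$ in turn, if $s$ does not yet lie in the image of $L$, apply Proposition~\ref{prop:relation} with $a_1 = \dots = a_{n-1} = a$ and $a_n = s^{-1}$, keeping the commutator $[a,t]$ non-trivial.
This provides a group $\Gamma_j$ onto which $L$ maps.

Consequently every finitely generated subgroup of $G$ is finite or equal to $G$.
Thus all proper subgroups of $G$ are locally finite.
None of them has finite index, as $G$ is finitely generated and infinite.
The quotient of $G$ by a maximal proper normal subgroup is therefore infinite, simple and amenable, and its proper subgroups are locally finite.
\end{proof}

\end{document}
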